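\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\hs}{\mathcal H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\lk}{\mathfrak l}
\newcommand{\II}{\mathbf I}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ghom}{g_{\mathrm{hom}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\calib}{cal}

\title[The optimal rate for planar surface energies]{The Optimal Rate in the Stochastic Homogenisation of Planar Surface Energies}
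\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We quantify the cell formula for the homogenised surface integrand. For random energies on planar partitions with any finite number of phases and a finite range of dependence, we prove that the error on a square of side $t$ is at most $C\exp(-c\sqrt{\log t})$, for every piecewise constant boundary datum. This rate is optimal up to the constants: in every dimension there is a periodic medium with twelve phases whose error is at least $\exp(-C\sqrt{\log t})$. For free-discontinuity functionals, whose surface integrand depends on a vector-valued jump, we obtain explicit rates in the plane and show that no algebraic rate holds in dimension three or higher.
\end{abstract}

\maketitle

{\small\noindent\textbf{Keywords:} quantitative stochastic homogenisation, free-discontinuity problems, Caccioppoli partitions, cell formula, infinite-order microstructures.}

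\section{Introduction}

In this article we study the speed of convergence of the \emph{surface cell formula}. Cagnetti, Dal Maso, Scardia, and Zeppieri \cite{CDMSZ} proved that stationary random free-discontinuity functionals homogenise, and that the effective surface integrand is
\begin{equation}\label{cell}
\ghom(\zeta,\nu)=\lim_{t\to+\infty}\frac1{t^{n-1}}\inf\int_{S_u\cap Q^\nu_t}g(\om,x,u^+-u^-,\nu_u)\,d\hs^{n-1}.
\end{equation}
Here $Q_t^\nu$ is a cube of side $t$ with a face orthogonal to $\nu$, and $u$ ranges over the piecewise constant $\R^m$-valued functions which, near $\partial Q^\nu_t$, agree with a flat jump from $0$ to $\zeta$. The same formula governs the energies
\begin{equation}\label{energy}
G(\om)(u,A)=\int_{S_u\cap A}g(\om,x,u^+,u^-,\nu_u)\,d\hs^{n-1}
\end{equation}
of partitions $u$ into finitely many phases \cite{AB,BR2}. In the random case the limit is produced by the Subadditive Ergodic Theorem, which gives no information on the error at a finite scale.

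Our main result is that, for planar partitions in media with a finite range of dependence, the worst possible error is of order
\[
\exp\big(-c\sqrt{\log t}\,\big).
\]
This is smaller than every power of $1/\log t$ and larger than every power of $1/t$. In particular, the algebraic rates known for uniformly convex volume energies have no counterpart for general surface energies, not even in periodic media.

\subsection{A brief literature review}
For elliptic equations and uniformly convex integral functionals the quantitative theory is well developed; see, e.g., Gloria and Otto \cite{GO} and Armstrong and Smart \cite{AS}.

For surface energies, the rates we know of concern \emph{two} phases. In periodic media the plane-like minimisers of Caffarelli and de la Llave \cite{CL} give an error of order $1/t$. In the plane the two-phase problem is a first-passage percolation problem, and for independent lattice weights Kesten \cite{Ke} and Alexander \cite{Al} proved algebraic rates, the latter $t^{-1/2}\log t$. Estimates for the effective toughness in Griffith-type models have been announced in lectures by Agresti, Clozeau, and Fischer; we have not seen a written account.

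The work closest to ours is by Bach and Ruf \cite{BR1}, who consider any finite number of phases. Under a multiscale functional inequality they bound the \emph{fluctuations} of the cell problem on flat boxes. They leave open the \emph{deterministic error}, that is, the distance between the expected value and $\ghom$. This is the quantity estimated here.

The scaling $\exp(-c\sqrt{|\log\e|})$ is known from a different problem, the singularly perturbed Tartar square. Upper bounds are due to Winter \cite{Wi} and Chipot \cite{Ch}, and lower bounds to R\"uland and Tribuzio \cite{RT}; see also Machill \cite{Ma}.

\subsection{The main results: Method of proof and comparison with previous works}
Theorem \ref{upper} is the upper bound. It needs neither convexity in the normal nor a triangle inequality between the phases, and its constants do not depend on the number of phases.

An interface between two phases may split into several layers, each of which may split again on a much finer scale. The two-phase arguments do not apply, because there is no single curve to follow and no comparison principle. We cut an arbitrary competitor along vertical lines, with a frequency inversely proportional to the local thickness of the interface. The cuts are cheap, and each piece is thick in relation to its own width. Hence it is either small enough to be compared with its expected energy, or it shows at least two layers under a fixed magnification. We rescale the pieces \emph{independently} to a common size and reassemble them in a new order. Reordering the pieces of a geodesic is an idea of Alexander \cite{Al}; here the gain comes from the rescaling. Since the number of layers doubles while the energy stays bounded, the error contracts by a fixed factor. An accuracy $\e$ requires about $|\log\e|$ contractions, each of which uses a ratio of scales polynomial in $1/\e$. This gives $\log t\approx|\log\e|^2$.

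Theorem \ref{lower} shows that this count cannot be improved. In our example an interface zigzags between two straight rails, and every second segment of the zigzag is a smaller copy of the whole structure. The lower bound follows from a bootstrap across scales, in the spirit of \cite{RT} but carried out in physical space.

Theorem \ref{jump} concerns formula \eqref{cell} itself. It gives explicit rates in the plane and excludes algebraic rates for $n\ge3$.

We do not prove an upper bound for $n\ge3$, and we do not know whether the planar rates are optimal for \eqref{cell}, where the set of phases is all of $\R^m$. The volume term of \cite{CDMSZ} is not considered.

\subsection{Outline of the paper}
Section \ref{S:notation} fixes the notation and Section \ref{S:setting} states the results. The upper bound is proved in Sections \ref{S:links} and \ref{S:iteration}, and the lower bound in Section \ref{S:lower}. Section \ref{S:jump} treats integrands depending on the jump. The Appendix contains a concentration estimate.

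\section{Notation}\label{S:notation}

\begin{itemize}
\item[(a)] $\M$ is a finite set of \emph{phases}. A \emph{partition} of an open set $A\subset\R^n$ is a function $u\colon A\to\M$ whose level sets have finite perimeter in $A$. Its jump set is $S_u$, the normal $\nu_u$ points towards $u^+$, and $\tr u$ is the trace on $\partial A$.
\item[(b)] A line is \emph{generic} for $u$ if the restriction of $u$ to it is a step function whose jump points, one-sided limits, and end values are given by $S_u$, $u^\pm$, and $\tr u$. For each unit vector $e$, almost every line parallel to $e$ is generic, and the integral over these lines of the number of points in a Borel set $B\subset S_u$ equals $\int_B|\nu_u\cdot e|\,d\hs^{n-1}$; see \cite[Section 3.11]{AFP}.
\item[(c)] $Q_t^\nu$ is a cube of side $t$, centred at $0$, with a face orthogonal to $\nu$. We write $Q_t:=(-t/2,t/2)^n$. The function $u_{a,b,\nu}$ equals $a$ where $x\cdot\nu>0$ and $b$ elsewhere.
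\item[(d)] A \emph{step datum} on a rectangle $R\subset\R^2$ is a piecewise constant function $\phi\colon\partial R\to\M$. The number of its jump points along the closed curve $\partial R$ is $N(\phi)$. We set $\phi_{s,z}(x):=\phi((x-z)/s)$, a step datum on $z+sR$.
\item[(e)] If $R=(x_0,x_1)\times(y_0,y_1)$, we set
\[
\Lambda_1(\phi):=|\{x:\phi(x,y_0)\ne\phi(x,y_1)\}|,\qquad \Lambda_2(\phi):=|\{y:\phi(x_0,y)\ne\phi(x_1,y)\}|,
\]
where $|\cdot|$ is the Lebesgue measure.
\item[(f)] Unless otherwise stated, $C$ and $c$ are positive absolute constants which may change from line to line.
\end{itemize}

\section{Setting of the problem and statements of the main results}\label{S:setting}

\subsection{Setting of the problem}
We fix a probability space $(\Omega,\mathcal T,P)$ and a constant $\beta\ge1$.

\begin{defn}[Admissible integrand]\label{admissible}
A measurable function $g\colon\Omega\times\R^n\times\M\times\M\times\mathbb S^{n-1}\to\R$ is \emph{admissible} if it satisfies the following conditions:
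\begin{itemize}
\item[(H1)] (bounds and symmetry) $1\le g(\om,x,a,b,\nu)=g(\om,x,b,a,-\nu)\le\beta$;
\item[(H2)] (semicontinuity) $g$ is upper semicontinuous in $(x,\nu)$;
\item[(H3)] (stationarity) the law of the family of random variables \eqref{energy} is invariant under translations by vectors of $\Z^n$, which we call \emph{periods};
\item[(H4)] (finite range of dependence) if $\dist(A,B)\ge1$, the variables $G(u,A')$ with $A'\subset A$ are independent of the variables $G(u,B')$ with $B'\subset B$.
\end{itemize}
\end{defn}

Deterministic periodic integrands satisfy (H3) and (H4). For a box $R$ and a boundary datum $\phi$ we set
\[
\mm(\phi,R):=\inf\{G(u,R): u\text{ is a partition of }R,\ \tr u=\phi\}.
\]

\begin{rem}\label{basic}
Let $n=2$ and let $\phi$ be a step datum on $R$. We shall use the following facts.

(i) Any partition $u$ of $R$ can be replaced, in a thin layer along $\partial R$, by a partition with trace $\phi$. Letting the width of the layer tend to zero gives
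\[
\mm(\phi,R)\le G(u,R)+\beta\hs^1(\{\tr u\ne\phi\}).
\]
In particular $\mm(\phi,R)\le\beta\hs^1(\partial R)$. By the same argument, prescribing the trace or the values near $\partial R$ leads to the same infimum.

(ii) If $R$ is divided into rectangles with matching data, then $\mm$, $\Lambda_1$, and $\Lambda_2$ are subadditive. By slicing, $\Lambda_i(\phi)\le\mm(\phi,R)$.

(iii) The infimum can be taken over a countable family which does not depend on $g$, so $\mm$ is measurable. Indeed, identify $u$ with the image of $\hs^1$, restricted to $S_u$, under $x\mapsto(x,u^+,u^-,\nu_u)$. These measures form a separable metrisable space in the weak$^*$ topology, on which $G$ is upper semicontinuous. This is the only use of (H2).
\end{rem}

\subsection{Statement of the main results}

\begin{thm}[Rate of convergence]\label{upper}
Let $n=2$, let $g$ be admissible, let $Q$ be a unit square with any orientation, and let $\phi$ be a step datum on $Q$. Set
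\[
X_t(z):=\frac1t\,\mm(\phi_{t,z},z+tQ),\qquad \e(t):=\exp\Big(-\frac1{100}\sqrt{\frac{\log t}{\beta}}\,\Big).
\]
There is a number $X_{\mathrm{hom}}$ such that, for every $z\in\R^2$ and every $t\ge\max\{e,(\log\#\M)^{10}\}$,
\begin{gather}
|\E X_t(z)-X_{\mathrm{hom}}|\le C(\beta^3+N(\phi))\,\e(t),\label{mean}\\
P\big(|X_t(z)-X_{\mathrm{hom}}|>C(\beta^3+N(\phi))\,\e(t)\big)\le C\exp(-ct^{1/4}).\label{prob}
\end{gather}
\end{thm}

For $Q=Q_1^\nu$ and $\phi=u_{a,b,\nu}$ we have $N(\phi)=2$, and $X_{\mathrm{hom}}$ is the homogenised integrand $\ghom(a,b,\nu)$. Other data describe junctions of several phases.

\begin{thm}[Optimality]\label{lower}
Let $n\ge2$ and $\#\M=12$. There exist an admissible integrand, which is deterministic, $\Z^n$-periodic, and Lipschitz, and two phases $a,b$, such that for all large $t$
\[
t^{1-n}\,\mm(u_{a,b,e_n},Q_t)\ge\ghom(a,b,e_n)+\exp\big(-C\sqrt{\log t}\,\big).
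\]
\end{thm}

We now recall the class $\mathcal G$ of \cite{CDMSZ}. It depends on constants $c_3\ge1$, $c_5\ge c_4>0$ and on a modulus of continuity $\sigma_2$. It consists of the Borel functions $g(x,\zeta,\nu)=g(x,-\zeta,-\nu)$, $\zeta\in\R^m\setminus\{0\}$, such that, omitting $x$ and $\nu$,
\begin{gather}
c_4\le g(\zeta)\le c_5(1+|\zeta|),\qquad |g(\zeta_1)-g(\zeta_2)|\le\sigma_2(|\zeta_1-\zeta_2|)\big(g(\zeta_1)+g(\zeta_2)\big),\label{G1}\\
g(\zeta_1)\le c_3g(\zeta_2)\ \text{ if }|\zeta_1|\le|\zeta_2|,\qquad g(\zeta_1)\le g(\zeta_2)\ \text{ if }c_3|\zeta_1|\le|\zeta_2|.\label{G2}
\end{gather}
Let $Y_t(\zeta,\nu)$ denote the normalised infimum in \eqref{cell}.

\begin{thm}[Integrands depending on the jump]\label{jump}
\mbox{}
\begin{itemize}
\item[(a)] Let $n=2$ and let $g$ be a stationary random integrand with realisations in $\mathcal G$. Assume that $\sigma_2(\rho)\le|\log\rho|^{-\gamma}$ for some $\gamma>0$ and all small $\rho$, and that $g(\om,x,a-b,\nu)$ satisfies {\rm(H2)--(H4)} on every finite $\M\subset\R^m$. For all $\zeta$, $\nu$, and large $t$, with probability at least $1-C\exp(-ct^{1/4})$,
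\[
|Y_t(\zeta,\nu)-\ghom(\zeta,\nu)|\le
\begin{cases}
C\exp(-c\sqrt{\log t})&\text{if $g$ is bounded, or nondecreasing in $|\zeta|$},\\
C/\log\log t&\text{in general}.
\end{cases}
\]
Here the constants depend on $m$, $|\zeta|$, $\gamma$, the data of $\mathcal G$, and the bound on $g$, if any.
\item[(b)] Let $n\ge3$ and $m=4$. For suitable data there exist a $\Z^n$-periodic Lipschitz integrand $g\in\mathcal G$ and a jump $\zeta$ such that $Y_t(\zeta,e_n)\ge\ghom(\zeta,e_n)+\exp(-C\sqrt{\log t})$ for all large $t$.
\end{itemize}
\end{thm}

\section{Proof of the upper bound: chains of links}\label{S:links}

In this section and the next we work under the assumptions of Theorem \ref{upper}. We use coordinates $(x,y)$ parallel to the sides of $Q$, and all rectangles are parallel to the axes. The periods then form a rotated lattice, and every closed disc of radius $1$ contains one of them. We fix $t$ and set
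\[
\e:=\e(t),\qquad\delta:=\e^2,\qquad L_0:=\sqrt t .
\]
Since $0\le X_t\le4\beta$, we may assume that
\begin{equation}\label{small}
\beta^2\e\le c_0
\end{equation}
for a small absolute constant $c_0$. Note also that $\e\ge t^{-1/100}$.

We compare the energy of a datum in a given realisation with its expected energy after a dilation by a factor $s$, namely
\[
\Phi_s(\phi,R):=\frac1s\sup_{z\in\R^2}\E\,\mm(\phi_{s,z},z+sR).
\]
By Remark \ref{basic}, $\Phi_s$ is subadditive, and for every partition $u$ of $R$
\begin{equation}\label{trivial}
\Phi_s(\phi,R)\le\beta\hs^1(S_u)+\beta\hs^1(\{\tr u\ne\phi\}).
\end{equation}

Fix two phases $a\ne b$, which we omit from the notation. A \emph{link} from $z$ to $z+v$, with $v_1>0$, is a pair $(\phi,S)$ of the following form. The rectangle $S$ has $z$ on its left side and $z+v$ on its right side. The datum $\phi$ equals $a$ on the arc of $\partial S$ below these two points and $b$ on the arc above them. We denote by $\lk(z,v)$ the value of $\mm$ for the link whose vertical range is $(z_2-3\beta|v|,z_2+3\beta|v|)$.

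\begin{lem}\label{link}
We have $|v|/2\le\lk(z,v)\le\beta|v|$, and $\lk(z,v)\le\mm(\phi,S)$ for every link from $z$ to $z+v$. Moreover, if $z_1'\le z_1$ and $z_1+v_1\le z_1'+v_1'$, then
\begin{equation}\label{widen}
\lk(z',v')\le\lk(z,v)+\beta|z-z'|+\beta|z+v-z'-v'|.
\end{equation}
\end{lem}

\begin{proof}
The first two bounds follow from Remark \ref{basic}(ii) and from the straight segment. Let $u$ be a competitor in $S$, extended by $a$ below and by $b$ above. We may assume that its energy is at most $\beta|v|$. Then some generic horizontal line with height in $(z_2+|v|,z_2+3\beta|v|)$ misses $S_u$, so that $u=b$ on it. Setting $u=b$ above this line does not increase the energy. We argue in the same way below, and obtain a competitor for $\lk(z,v)$. To prove \eqref{widen}, prolong a competitor for $\lk(z,v)$ by two straight segments.
\end{proof}

For $L>0$ and $v_1>0$ we define
\[
\Gamma(v):=\sup_{z\in\R^2}\E\,\lk(z,v),\qquad
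\Gamma_L(v):=\inf\Big\{\sum_i\lambda_i\Gamma(v^i):\ \sum_i\lambda_iv^i=v,\ \lambda_i\ge0,\ v_1^i>0,\ |v^i|\le L\Big\},
\]
where the sums are finite. The function $\Gamma_L$ is positively $1$-homogeneous, subadditive, nonincreasing in $L$, and at most $\beta|v|$. Writing $v+ye_2=(1-\eta)v+(\eta v+ye_2)$ and letting $\eta\to0$, we see that it is $\beta$-Lipschitz in $v_2$. By Lemma \ref{link}, every link with increment $v$ satisfies
\begin{equation}\label{linkPhi}
\Gamma_L(v)\le\Gamma(sv)/s\le\Phi_s(\phi,S)\qquad\text{if }s|v|\le L.
\end{equation}
The next lemma is a converse for large $s$.

\begin{lem}[Reassembling]\label{chain}
Let $(\phi,S)$ be a link with increment $v$ and height at least $20\beta L/s$. Then $\Phi_s(\phi,S)\le\Gamma_L(v)+C\beta^2L/s$.
\end{lem}

\begin{proof}
After a dilation we may take $s=1$. Moving the two end points vertically, we may assume that they are at distance at least $10\beta L$ from the horizontal sides. This changes both $\Phi_1$ and $\Gamma_L$ by at most $C\beta^2L$.

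The weights $\lambda_i$ in the definition of $\Gamma_L$ solve a linear programme with two equality constraints, so two vectors suffice. Let $v=\lambda_1v^1+\lambda_2v^2$, $k_i:=\lfloor\lambda_i\rfloor$, and $k:=k_1+k_2$. Arrange $k_1$ copies of $v^1$ and $k_2$ copies of $v^2$ so that $\lfloor jk_1/k\rfloor$ of the first $j$ vectors equal $v^1$. The partial sums stay within $4L$ of the segment $[0,v]$. Hence the rectangles defining $\lk$ for the successive increments, starting from the left end point, lie side by side in $S$.

We fill them with almost minimisers, extended by $a$ below and by $b$ above, and close the remaining gap by a segment of length at most $2L$. For every translate of $S$, the expected energy is at most $\lambda_1\Gamma(v^1)+\lambda_2\Gamma(v^2)+2\beta L$, up to an arbitrarily small error.
\end{proof}

The following lemma is the only step of the proof of \eqref{mean} which uses (H4).

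\begin{lem}[Typical realisations]\label{typical}
Let $V$ be a square of side at most $t^2$. Outside an event of probability at most $C\e$,
\begin{equation}\label{good}
\Gamma_{2|v|}(v)\le(1+\e)\,\lk(z,v)
\end{equation}
for all $a\ne b$ and all $z,z+v\in\overline V$ with $v_1\ge L_0$, and the same holds with the coordinates interchanged.
\end{lem}

\begin{proof}
Given $z$ and $v$, choose $z',v'$ with integer coordinates, within distance $C$ of $z,v$, to which \eqref{widen} applies. At most $C(\#\M)^2t^8$ links arise in this way. By Proposition \ref{concentration}, all of them satisfy
\[
\E\,\lk(z',v')\le\lk(z',v')+C\beta^3|v'|^{3/4},
\]
outside an event of probability at most $C(\#\M)^2t^8\exp(-ct^{1/8})\le C\e$.

Let $v'':=v'+2e_1$. For any $z''$ there is a period $k$ with $|z'+k-z''-e_1|\le1$. Applying \eqref{widen} to the links $(z'+k,v')$ and $(z'',v'')$, and using (H3), we get $\Gamma(v'')\le\E\,\lk(z',v')+4\beta$. Therefore
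\[
\Gamma(v'')\le\lk(z,v)+C\beta^3|v|^{3/4}.
\]
Since $|v''-v|\le C$ and $\delta L_0$ is large, the vector $v-(1-\delta)v''$ has positive first component and length at most $2\delta|v|$. Thus $\Gamma_{2|v|}(v)\le\Gamma(v'')+2\beta\delta|v|$. By \eqref{small} and $L_0^{-1/4}\le\e^{12}$, the two error terms add up to at most $\e|v|/2\le\e\,\lk(z,v)$.
\end{proof}

\section{Proof of the upper bound: the iteration}\label{S:iteration}

We fix a square $V$ and a realisation for which the conclusion of Lemma \ref{typical} holds. The argument is now deterministic.

\begin{defn}\label{defI}
Let $L\ge L_0$ and $\tau,\kappa_1,\kappa_2\ge0$. We say that $\II(L;\tau,\kappa_1,\kappa_2)$ holds if
\begin{equation}\label{I}
\Phi_s(\phi,R)\le(1+\tau)\,\mm(\phi,R)-\kappa_1\Lambda_1(\phi)-\kappa_2\Lambda_2(\phi)+\e\ell N(\phi)
\end{equation}
for every $\ell\ge L$, every rectangle $R\subset V$ with both sides in $[\ell,2\ell]$, every step datum $\phi$, and every $s\ge L/\ell$.
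\end{defn}

By \eqref{trivial} we have $\Phi_s\le\beta\,\mm$. Since $\Lambda_i\le\mm$, it follows that
\begin{equation}\label{start}
\II(L_0;2\beta,\beta/2,\beta/2)\quad\text{holds}.
\end{equation}
We shall show that $\kappa_1$ and $\kappa_2$ can be doubled, and that this gain can be traded for a smaller $\tau$.

Let $S=(x_0,x_1)\times(y_0,y_1)$ have sides at least $3r$, and let $u$ be a partition of $S$ whose trace is a step datum $\phi$. For $\theta\in[0,1)^2$, consider the grid of mesh $r$ through the point $r\theta$, and discard the lines at distance less than $r$ from the parallel sides of $S$. The remaining lines divide $S$ into cells $R'$ with sides in $[r,2r]$. For almost every $\theta$ the traces of $u$ define matching step data $\phi'$ on the cells. We denote by $\Lambda_i^r(u,S)$ the mean over $\theta$ of $\sum_{R'}\Lambda_i(\phi')$. Note that $\Lambda_i^r(u,S)\ge\Lambda_i(\phi)$.

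Let $a(x):=\phi(x,y_0)$ and $b(x):=\phi(x,y_1)$. On a generic vertical line with $a(x)\ne b(x)$ we define the \emph{height}
\[
h(x):=y_0+|\{y:u(x,y)=a(x)\}|\in(y_0,y_1).
\]
The \emph{model step} at $x$ equals $a(x)$ below $h(x)$ and $b(x)$ above. The \emph{thickness} $w(x)$ is the measure of the set where $u(x,\cdot)$ differs from the model step.

\begin{lem}[Refinement]\label{refine}
If $\II(L;\tau,\kappa_1,\kappa_2)$ holds, $S\subset V$, $r\ge L$, and $sr\ge L$, then
\begin{equation}\label{ref1}
\Phi_s(\phi,S)\le(1+\tau+4\e)G(u,S)-\kappa_1\Lambda_1^r(u,S)-\kappa_2\Lambda_2^r(u,S)+\e rN(\phi).
\end{equation}
Moreover, for every $w_*>0$,
\begin{equation}\label{ref2}
\Lambda_1^r(u,S)\ge2\Lambda_1(\phi)-|\{x:a(x)\ne b(x),\ w(x)\le w_*\}|-\frac{4r}{w_*}G(u,S).
\end{equation}
\end{lem}

\begin{proof}
For almost every $\theta$, the sum $\sum N(\phi')$ is at most $N(\phi)$ plus twice the number of jumps of $u$ along the grid lines. Its mean is therefore at most $N(\phi)+4\hs^1(S_u)/r$. Also $\sum\mm(\phi',R')\le G(u,S)$. Summing \eqref{I} over the cells and averaging gives \eqref{ref1}.

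The sum $\sum\Lambda_1(\phi')$ is the integral in $x$ of the number of changes of phase in the sequence obtained by sampling $u(x,\cdot)$ at the horizontal grid lines and at the two ends. If $a(x)\ne b(x)$ there is at least one change. Suppose that there is exactly one, and let $j(x)$ be the number of jumps of $u(x,\cdot)$. Outside the rows which contain a jump, $u(x,\cdot)$ agrees with a single step from $a(x)$ to $b(x)$. These rows have measure at most $2rj(x)$, so the position of the step is within $2rj(x)$ of $h(x)$, and $w(x)\le4rj(x)$. Since $\int j\,dx\le G(u,S)$, Chebyshev's inequality gives \eqref{ref2}.
\end{proof}

The next proposition is the key step.

\begin{prop}[Doubling]\label{doubling}
If $\II(L;\tau,\kappa_1,\kappa_2)$ holds and $2\kappa_1+\kappa_2\le\tau\le3\beta$, then $\II(\delta^{-6}L;\tau+5\e,2\kappa_1,\kappa_2)$ holds. The same is true with the roles of $\kappa_1$ and $\kappa_2$ interchanged.
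\end{prop}

\begin{proof}
Let $\ell\ge\delta^{-6}L$ and $s\ell\ge\delta^{-6}L$, let $R$ and $\phi$ be as in Definition \ref{defI}, and let $u$ have trace $\phi$. Set $E:=G(u,R)$ and $N:=N(\phi)$. We may assume that $N\ge1$.

\smallskip\noindent\textbf{Step 1.} We choose the cuts. Let $\mu$ be the projection on the $x$-axis of $\hs^1$ restricted to $S_u$, and let
\[
Z:=\{x:\mu([x-\rho,x+\rho])\le\rho/\delta\ \text{ for all }\rho>0\}.
\]
By the maximal inequality, $|\R\setminus Z|\le C\delta E$.

The base of $R$ splits into at most $2N$ intervals on which $a$ and $b$ are constant. From each of those with $a\ne b$ we remove a segment of length $\delta\ell$ at both ends. Let $I$ be one of the resulting intervals, if nonempty, and set
\begin{equation}\label{clock}
F(x):=\int_{I\cap Z\cap(-\infty,x)}\frac{dx'}{w(x')+\delta L_0}.
\end{equation}
For $\vartheta\in(0,1)$ we call \emph{cuts} the points of $I$ where $\delta F\in\vartheta+\Z$. By the area formula, for every Borel function $\psi\ge0$,
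\[
\int_0^1\sum_{x\text{ cut}}\psi(x)\,d\vartheta=\delta\int_{I\cap Z}\frac{\psi}{w+\delta L_0}\,dx .
\]
Hence we can choose $\vartheta$ so that each value is attained at most once, all cuts are generic and belong to $Z$, and $\sum w(x)\le\delta|I|$. If $I$ contains only one cut, we discard it. Note that $\sum_I|I|\le\Lambda_1(\phi)\le E$.

In a thin vertical layer around each cut $x$ we replace $u$ by the model step at $x$. Since $x\in Z$, the slices of $u$ near $x$ converge in measure to $u(x,\cdot)$. Thus we can take layers of total width at most $\delta\ell$ such that the new partition $u'$, which still has trace $\phi$, satisfies
\begin{equation}\label{uprime}
G(u',R)\le(1+2\beta\delta)E+\delta\ell.
\end{equation}

\smallskip\noindent\textbf{Step 2.} We classify the pieces. The cuts divide $R$ into vertical strips $S$, on which $u'$ has step data $\phi_S$. A strip between two consecutive cuts $x<x'$ of the same interval $I$ is a link. Let $d_S$ be its width and $v_S$ its increment. From $F(x')-F(x)=1/\delta$ we get $d_S\ge L_0$. From $x\in Z$ we get $|h(x')-h(x)|\le\mu([x,x'])\le d_S/\delta$. Therefore
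\begin{equation}\label{slope}
d_S\ge L_0,\qquad|v_S|\le2d_S/\delta.
\end{equation}
We call the link \emph{short} if $d_S<\delta^{-3}L$, and \emph{long} otherwise. The remaining strips are called \emph{fixed}. They have width at least $\delta\ell$, and their data have at most $5N$ jumps in total.

Set $\ell_S:=d_S$ for long links and $\ell_S:=\ell$ for fixed strips. For these two kinds of strips, let $T_S$ be the set of those $x$ in the base of $S$ where $a\ne b$ and the thickness of $u'$ is at most $\delta^2\ell_S$. We claim that
\begin{equation}\label{thin}
\sum_S|T_S|\le C\delta(E+\ell N).
\end{equation}
The complement of $Z$, the layers, and the removed segments satisfy this bound. On the rest of $T_S$ the integrand in \eqref{clock} is at least $1/(2\delta^2\ell_S)$, because $\delta L_0\le\delta^2\ell_S$. The increment of $F$ is $1/\delta$ over a link, and at most $2/\delta$ over the part of $I$ not covered by links. Hence each long link contributes at most $2\delta d_S$, and each interval $I$ contributes at most $4\delta\ell$ to the fixed strips. This proves \eqref{thin}.

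\smallskip\noindent\textbf{Step 3.} We estimate each piece. Let $L_*:=4\delta^{-4}L$ and
\[
B_S:=(1+\tau+4\e)G(u',S)-2\kappa_1\Lambda_1(\phi_S)-\kappa_2\Lambda_2(\phi_S).
\]
For fixed strips and long links we apply Lemma \ref{refine} with $r=\delta^3\ell_S\ge L$ and $w_*=\delta^2\ell_S$. For every $s'\ge L/r$ it gives
\begin{equation}\label{piece}
\Phi_{s'}(\phi_S,S)\le B_S+\kappa_1\big(|T_S|+4\delta G(u',S)\big)+\delta^3\ell_SN(\phi_S).
\end{equation}
For a fixed strip we take $s'=s$. For a long link we take instead $s'=L/r$, which depends on the link. Then $s'|v_S|\le L_*$ by \eqref{slope}, so by \eqref{linkPhi} the right-hand side of \eqref{piece} is an upper bound for $\Gamma_{L_*}(v_S)$.

For a short link we have $2|v_S|\le L_*$. By \eqref{good} and Lemma \ref{link},
\[
\Gamma_{L_*}(v_S)\le(1+\e)G(u',S)\le B_S,
\]
where we used $\Lambda_i(\phi_S)\le G(u',S)$ and $2\kappa_1+\kappa_2\le\tau$.

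\smallskip\noindent\textbf{Step 4.} We reassemble. The links over an interval $I$ form a single link $(\phi_I,S_I)$, whose increment is $\sum_{S\subset S_I}v_S$. Its height is at least $\ell$, and $L_*/s\le4\delta^2\ell$. By Lemma \ref{chain} and the subadditivity of $\Gamma_{L_*}$,
\[
\Phi_s(\phi_I,S_I)\le\sum_{S\subset S_I}\Gamma_{L_*}(v_S)+C\beta^2\delta^2\ell .
\]
We add these inequalities to \eqref{piece} for the fixed strips. Using Step 3, \eqref{uprime}, \eqref{thin}, and $\sum_S\Lambda_i(\phi_S)\ge\Lambda_i(\phi)$, we obtain
\[
\Phi_s(\phi,R)\le(1+\tau+4\e)E-2\kappa_1\Lambda_1(\phi)-\kappa_2\Lambda_2(\phi)+C\beta^2\delta(E+\ell N).
\]
By \eqref{small} we have $C\beta^2\delta\le\e$, and we conclude by minimising over $u$. The last assertion follows by interchanging the coordinates.
\end{proof}

\begin{prop}[Contraction]\label{contraction}
Let $448\beta\e\le\tau\le2\beta$ and $\tau':=(1-\frac1{32\beta})\tau$. If $\II(L;\tau,\tau/4,\tau/4)$ holds, then $\II(\delta^{-13}L;\tau',\tau'/4,\tau'/4)$ holds.
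\end{prop}

\begin{proof}
Applying Proposition \ref{doubling} once in each direction gives $\II(\delta^{-12}L;\tau+10\e,\tau/2,\tau/2)$. Let $\ell,R,\phi,s$ be as in Definition \ref{defI}, with $L$ replaced by $\delta^{-13}L$, and let $u$ have trace $\phi$. Set $r:=\delta\ell$ and $\Lambda:=\Lambda_1^r(u,R)+\Lambda_2^r(u,R)$. By \eqref{ref1},
\begin{equation}\label{first}
\Phi_s(\phi,R)\le(1+\tau+14\e)G(u,R)-\tfrac\tau2\Lambda+\e rN(\phi).
\end{equation}

We now use a second competitor. At each point of $R$, let $\bar u$ be the value of $u$ at the nearest interior vertex of the grid. It is constant on rectangles with sides at most $3r$. Let $K$ be the number of grid edges, not contained in $\partial R$, whose end points carry different phases. Then
\[
\hs^1(S_{\bar u})+\hs^1(\{\tr\bar u\ne\phi\})\le3r(K+N(\phi)).
\]
By Fubini's Theorem the mean of $rK$ over $\theta$ is at most $\Lambda$. Hence \eqref{trivial} gives
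\begin{equation}\label{second}
\Phi_s(\phi,R)\le3\beta\Lambda+3\beta rN(\phi).
\end{equation}

We combine \eqref{first} and \eqref{second} with weights $1-\lambda$ and $\lambda$, where $\lambda:=\tau/(16\beta)\le1/8$. The coefficient of $\Lambda$ is at most $-\frac7{16}\tau+\frac3{16}\tau=-\tau/4$. That of $G(u,R)$ is at most $1+\tau+14\e-\lambda\le1+\tau'$, and that of $N(\phi)$ is at most $\e\ell$. Since $\Lambda\ge\Lambda_1(\phi)+\Lambda_2(\phi)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Starting from \eqref{start}, we apply Proposition \ref{contraction} until $\tau<448\beta\e$. This takes $k\le33\beta\log(1/\e)$ steps. By the definition of $\e$,
\[
\log\delta^{-13k}\le858\,\beta\log^2(1/\e)\le\tfrac12\log t .
\]
Hence $\delta^{-13k}L_0\le t$, and $\II(t;448\beta\e,0,0)$ holds.

Let $t',t''\in[t,t^2]$ and $z',z''\in\R^2$. We take $V=R=z'+t'Q$, $\ell=t'$, and $s=t''/t'$. Outside an event of probability at most $C\e$ we obtain
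\[
\E X_{t''}(z'')\le(1+448\beta\e)X_{t'}(z')+\e N(\phi).
\]
Since $0\le X_{t'}\le4\beta$, taking expectations and exchanging the roles of the two squares gives
\[
|\E X_{t''}(z'')-\E X_{t'}(z')|\le C(\beta^2+N(\phi))\,\e(t).
\]
We apply this with $t$ replaced by $t^{2^i}$, $i\ge0$. By \eqref{small}, $\sum_i\e(t^{2^i})\le C\e(t)$. Therefore $\E X_t(z)$ has a limit, independent of $z$, and \eqref{mean} holds. Estimate \eqref{prob} follows from \eqref{mean} and Proposition \ref{concentration}, because $t^{-1/4}\le\e(t)$.
\end{proof}

\section{Proof of the lower bound}\label{S:lower}

We first take $n=2$, with the standard coordinates $(x,y)$. The phases are the pairs $(\sigma,j)\in\{0,1\}\times\Z_6$. Let $\pi_j\in\{0,1\}$ be the parity of $j$. We encode $j$ by
\[
p:=\lceil j/2\rceil\bmod3,\qquad q:=\lfloor j/2\rfloor\bmod3,\qquad\text{so that}\qquad p-q=\pi_j\ \text{ in }\Z_3.
\]
Passing from $j$ to $j+1$ changes only $p$ if $j$ is even, and only $q$ if $j$ is odd. The following interfaces are \emph{preferred}:
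\[
\begin{array}{l|c|c|c|c|c}
&\text{above}&\text{below}&\text{slope }s,\ j\text{ even}&\text{slope }s,\ j\text{ odd}&\text{lines }\mathcal L\\\hline
\text{lower rail}&(0,j+1)&(0,j)&0&-2&y-sx\in\frac12+\Z\\
\text{upper rail}&(1,j)&(1,j+1)&0&-2&y-sx\in\frac12+\Z\\
\text{stroke}&(1,j)&(0,j)&-4&2&y-sx\in\Z
\end{array}
\]
If $a$ (above) and $b$ (below) appear in the table, and $\nu_*$ is the upward unit normal to the lines $\mathcal L$, we set
\[
\pen(z,a,b,\nu)=\pen(z,b,a,-\nu):=\min\{1,|\nu-\nu_*|+\dist(z,\mathcal L)\}.
\]
For all other pairs we set $\pen:=1$. With $\rho:=(1-2\sigma)\pi_j$, let $\Pi(\sigma,j):=3(-\rho,7\sigma+\rho)\in\R^2$, and define
\[
\calib(a,b,\nu):=(\Pi(a)-\Pi(b))\cdot\nu,\qquad g:=\max\{1,\calib\}+\pen .
\]
This integrand is admissible, periodic, and Lipschitz. Per unit of horizontal length, $\calib$ equals $3$ on rails and odd strokes, and $21$ on even strokes. Hence $\calib\ge1$ and $g=\calib$ on all preferred interfaces.

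\begin{lem}\label{calibrated}
For $a=(1,0)$ and $b=(0,0)$ we have $\ghom(a,b,e_2)=\calib(a,b,e_2)$. Every partition $u$ of $Q_t$ with the trace of $u_{a,b,e_2}$ satisfies
\begin{equation}\label{excess}
G(u,Q_t)-t\,\ghom(a,b,e_2)\ge\int_{S_u}\pen\,d\hs^1 .
\end{equation}
\end{lem}

\begin{proof}
By the Divergence Theorem, the integral of $\calib$ over $S_u$ depends only on $\tr u$. Hence $\Delta:=\ghom-\calib\ge0$, and \eqref{excess} follows from the first assertion. Moving a flat interface to the nearest line of $\mathcal L$ shows that $\Delta=0$ on preferred interfaces.

The function $\ghom$ is the integrand of a $\Gamma$-limit \cite{AB}, hence of a lower semicontinuous functional. Therefore it is subadditive in the phases and its $1$-homogeneous extension is convex in $\nu$ \cite[Theorem 5.11]{AFP}. The same is then true of $\Delta$.

Let $s_j\in\{0,-2\}$ be the slope of the rails of index $j$, and let $\Delta_j:=\Delta((1,j),(0,j),(-s_j,1))$. Splitting off the two rails gives
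\[
\Delta_j\le\Delta((1,j+1),(0,j+1),(-s_j,1)).
\]
Now $s_j$ is the mean of $s_{j+1}$ and of the slope of the stroke of index $j+1$. By convexity $\Delta_j\le\frac12\Delta_{j+1}$ for all $j\in\Z_6$, whence $\Delta_0=0$.
\end{proof}

\begin{prop}\label{rigid}
Let $t$ be large and let $u$ agree with $u_{a,b,e_2}$ near $\partial Q_t$. Then $\int_{S_u}\pen\,d\hs^1\ge t\exp(-C\sqrt{\log t})$.
\end{prop}

\begin{proof}
We extend $u$ by the boundary datum and regard $\sigma,j,p,q$ as functions on $\R^2$. For $W\subset\R$, let $\mu(W)$ be the integral of $\pen$ over $S_u\cap Q_t\cap(W\times\R)$. Let $W_0:=(-t/2,t/2)$.

\smallskip\noindent\textbf{Step 1.} We show that the jump set of $\sigma$ is almost a zigzag. Let $\Sigma$ be the set of points of $S_u\cap Q_t$ where the phases are those of a stroke and $\pen<1/10$. On $\Sigma$, the normal pointing into $\{\sigma=1\}$ has second component at least $1/10$. Over any $W\subset W_0$, the length of $S_\sigma\setminus\Sigma$ is at most $10\mu(W)$.

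Call $x\in W_0$ \emph{regular} if the vertical line through $x$ is generic and meets $S_\sigma$ only in $\Sigma$. Such a line meets $S_\sigma$ exactly once, at the height
\[
h(x):=\int_\R\big(\chi_{\{y>0\}}-\sigma(x,y)\big)\,dy .
\]
On any other generic vertical line, upward and downward jumps of $\sigma$ alternate, so there are at most twice as many points of $\Sigma$ as of $S_\sigma\setminus\Sigma$. Thus the part of $S_\sigma$ over the irregular points of $W$ has length at most $C\mu(W)$.

Let $U_+$ and $U_-$ be the sets of regular points at which the stroke is odd and even, respectively. Since $Dh$ is the projection of $-D_x\sigma$, we obtain
\begin{equation}\label{zigzag}
|W\setminus(U_+\cup U_-)|+\big|Dh-(2\chi_{U_+}-4\chi_{U_-})\,dx\big|(W)\le C\mu(W)\qquad\text{for }W\subset W_0.
\end{equation}
We measure the mixing of the two slopes by
\[
M(W):=\min\{|U_+\cap W|,|U_-\cap W|\}.
\]
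Since $Dh(W_0)=0$, \eqref{zigzag} gives
\begin{equation}\label{top}
M(W_0)\ge t/3-C\mu(W_0).
\end{equation}

We shall also use the following consequence of \eqref{zigzag} and of the chain rule in $BV$, applied to a primitive of $\chi_B$. For every interval $W=(x_0,x_1)\subset W_0$ and every Borel set $B$,
\begin{equation}\label{levels}
\Big|\,2|U_+\cap W\cap h^{-1}(B)|-4|U_-\cap W\cap h^{-1}(B)|-\int_{h(x_0+)}^{h(x_1-)}\chi_B\,dy\Big|\le C\mu(W).
\end{equation}
The same holds for $\tilde h(x):=h(x)+2x$, with the coefficients $2$ and $4$ interchanged.

\smallskip\noindent\textbf{Step 2.} We show that mixing must occur on a much smaller scale. Let an interval $W\subset W_0$ be divided into $\lambda$ equal intervals $W'$, and let $W^*$ be the concentric interval of length $13|W|$. We claim that
\begin{equation}\label{bootstrap}
M(W)\le C\sum_{W'}M(W')+C\lambda\,\mu(W^*),
\end{equation}
with $C$ independent of $\lambda$.

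We may assume that $\mu(W)\le c|W|$, so that $|Dh|(W)\le5|W|$. Let $I$ and $\tilde I$ be the smallest intervals containing the values of $h$ and $\tilde h$ on $W$. Any two lines $\{y=\xi\}$ and $\{y+2x=\eta\}$, with $\xi\in I$ and $\eta\in\tilde I$, meet over $W^*$.

Call $\xi\in I$ \emph{good} if $\{y=\xi\}$ is generic and $p$ is constant on its part over $W^*$. Call $\eta\in\tilde I$ \emph{good} if the same holds for $q$ on $\{y+2x=\eta\}$. Wherever $p$ jumps we have $|\nu_u\cdot e_1|\le\pen$, and wherever $q$ jumps we have $|\nu_u\cdot(1,-2)|\le\sqrt5\,\pen$. Hence the bad levels have measure at most $C\mu(W^*)$. Declaring a null set of further levels bad, we may assume that each value of $p$ or $q$ which occurs on a good level occurs on a set of good levels of positive measure.

Looking at the intersection points, we see that any such values satisfy $p-q\in\{0,1\}$. The differences of two subsets of $\Z_3$ with two elements each cover $\Z_3$. Therefore one of $p$ and $q$ takes at most one value on the good levels. Suppose that it is $q$; in the other case we use $\tilde h$ instead of $h$ in the last paragraph of this step.

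Let $\mathcal N$ be the set of those $x\in W$ which are irregular, or for which $h(x)$ or $\tilde h(x)$ is bad. Apply \eqref{levels} on each $W'$, for $h$ and for $\tilde h$, with $B$ the corresponding set of bad levels. One of the first two terms is at most $4M(W')$, and the integral is at most $|B|$ in absolute value. It follows that
\[
|\mathcal N|\le C\sum_{W'}M(W')+C\lambda\,\mu(W^*).
\]

For $x\in W\setminus\mathcal N$, the parity of the stroke is determined by the value of $p$ on the good level $h(x)$. Thus there are disjoint Borel sets $B_\pm$ with $h(U_\pm\cap W\setminus\mathcal N)\subset B_\pm$. If $h(x_1-)\le h(x_0+)$, then \eqref{levels} with $B=B_+$ gives $2|U_+\cap W\setminus\mathcal N|\le4|\mathcal N|+C\mu(W)$. Otherwise, the choice $B=B_-$ gives $4|U_-\cap W\setminus\mathcal N|\le2|\mathcal N|+C\mu(W)$. In both cases \eqref{bootstrap} follows.

\smallskip\noindent\textbf{Step 3.} We show that mixing is costly on the scale of the medium. At a point common to the two families of stroke lines, $y$ and $y+2x$ belong to $\frac13\Z$, so the point lies on no rail line. By periodicity there is $r_0\in(0,1)$ such that every set of diameter at most $r_0$ is at distance at least $r_0$ either from one of the two families of stroke lines, or from all rail lines. We claim that
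\begin{equation}\label{bottom}
M(W)\le C\mu(W)\qquad\text{if }|W|\le r_0/13.
\end{equation}
We may assume that $\mu(W)\le c|W|$. Then the graph of $h$ over $W$ lies in a rectangle $W\times J$ with $|J|=12|W|$. If this rectangle is far from a family of stroke lines, then $U_+\cap W$ or $U_-\cap W$ has measure at most $\mu(W)/r_0$. Otherwise the jump set of $j$ in the rectangle has length at most $\mu(W)/r_0<|J|$. Then $j$ is constant on a set of horizontal segments of positive measure. Consequently it takes one and the same value on all vertical segments, except for a set of measure at most $\mu(W)/r_0$. This proves \eqref{bottom}.

\smallskip\noindent\textbf{Step 4.} We conclude. Let $\lambda:=\lceil\exp\sqrt{\log t}\,\rceil$, and let $M_i$ be the sum of $M(W)$ over the division of $W_0$ into $\lambda^i$ equal intervals. The intervals $W^*$ have bounded overlap, so \eqref{bootstrap} gives $M_i\le CM_{i+1}+C\lambda\mu(W_0)$. By \eqref{bottom}, $M_k\le C\mu(W_0)$ for some $k\le\sqrt{\log t}+C$. Together with \eqref{top} this yields $t\le C^{k+1}\lambda\,\mu(W_0)$, which is the assertion.
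\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
For $n=2$, combine Lemma \ref{calibrated} and Proposition \ref{rigid}. For $n>2$, use the same definitions in the variables $(x,y)=(x_1,x_n)$, with hyperplanes instead of lines. The proof of Lemma \ref{calibrated} is unchanged. If $\nu'$ is the projection of $\nu$ on the $(x_1,x_n)$-plane, then $|\nu'/|\nu'|-\nu_*|\le2|\nu-\nu_*|$. By the coarea formula, the integral of the planar penalties of the slices of $u$ is therefore at most $2\int_{S_u}\pen\,d\hs^{n-1}$. We conclude by applying Proposition \ref{rigid} to almost every slice.
\end{proof}

\section{Surface integrands depending on the jump}\label{S:jump}

\begin{proof}[Proof of Theorem \ref{jump}(a)]
We reduce the problem to finitely many phases. The first step is the truncation of \cite[Lemma 4.1]{CDMSZ0}, which we repeat to keep track of the constants.

Let $\psi_\lambda(y):=\min\{|y|,(2\lambda-|y|)^+\}\,y/|y|$, a $1$-Lipschitz map bounded by $\lambda$. Given a competitor $u$, set $\varrho:=\max\{|u^+|,|u^-|\}$ on $S_u$, and compare $\psi_\lambda(u)$ with $u$. Where $\varrho\le\lambda$ the jump is unchanged. Where $\varrho>(c_3+2)\lambda$, either the jump disappears, or it has size at most $\lambda$ and replaces a jump of size at least $c_3\lambda$; by \eqref{G2} the integrand does not increase. Elsewhere the integrand is multiplied by at most $c_3$. Hence, for one of the values $\lambda=(c_3+2)^i|\zeta|$ with $0\le i<k$, the energy is multiplied by at most $1+c_3/k$. The new competitor is bounded by $K:=(c_3+2)^k|\zeta|$. If $g$ is nondecreasing in $|\zeta|$, we project instead on the ball of radius $K:=|\zeta|$, at no cost.

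Next, let $\M$ be a $\rho$-net of this ball which contains $0$ and $\zeta$, with $\#\M\le(C+CK/\rho)^m$. Rounding the values of a piecewise constant function to $\M$ gives a partition \cite[Theorem 4.23]{AFP} and changes each jump by at most $2\rho$. By \eqref{G1}, for small $\rho$ the energy is multiplied by at most $1+3\sigma_2(2\rho)$.

Thus, on squares of every size, the infima over $\R^m$ and over $\M$ differ by a factor at most $(1+c_3/k)(1+3\sigma_2(2\rho))$. The same is true of their limits. We apply Theorem \ref{upper} to $g/c_4$ on $\M$, with $\rho:=\exp(-t^{1/20})$.

If $g$ is bounded, we take $k:=\lfloor t^{1/20}\rfloor$. In this case and in the monotone case, $\beta$ does not depend on $t$ and the reduction costs a negative power of $t$. In general, we take $k:=\lfloor c\log\log t\rfloor$, so that $\beta=c_5(1+2K)/c_4\le C\sqrt{\log t}$. Then the term $c_3/k$ dominates the error. In all cases $\log\#\M\le t^{1/10}$ for large $t$.
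\end{proof}

In \eqref{cell} interfaces can cross freely, so the rails of Section \ref{S:lower} would not confine the zigzag. In three dimensions the same effect is obtained by alternating the direction of its ridges.

\begin{proof}[Proof of Theorem \ref{jump}(b)]
It is enough to treat $n=3$; higher dimensions follow by slicing, as in the proof of Theorem \ref{lower}. We write $x=(x',x_3)$, and $\nu(A)$ for the upward unit normal to a graph with gradient $A\in\R^2$.

\smallskip\noindent\textbf{Step 1.} We define the integrand. Let $(f_j)_{j\in\Z_4}$ be the canonical basis of $\R^4$, let
\[
A_0=(0,0),\quad A_1=(1,0),\quad A_2=(1,1),\quad A_3=(0,1),\qquad B_j:=2A_{j-1}-A_j,
\]
and let $\bar A:=(\frac12,\frac12)$. The set $\mathcal K$ of preferred triples $(x,\zeta,\nu)$ consists of the \emph{rails} $(x,f_j-f_{j+1},\nu(A_j))$ with $x$ arbitrary, of the \emph{strokes} $(x,f_j,\nu(B_j))$ with $x_3-B_j\cdot x'\in\Z$, and of their images under $(\zeta,\nu)\mapsto(-\zeta,-\nu)$. Let $d$ be the distance from $\mathcal K$, and set
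\[
\calib(\zeta,\nu):=6\sum_j\zeta_j\big(\nu_3-(A_j-\bar A)\cdot(\nu'+\nu_3\bar A)\big),\qquad
g:=\max\big\{1,\calib+K\min\{d,|\zeta|\}\big\},
\]
where $K$ is a constant such that $|\calib|\le K|\zeta|/2$.

On $\mathcal K$ we have $\calib=3|\nu_3|>1$, so $g=\calib$ there. Since $\big|d-|\zeta|\big|\le C$, we have
\[
\max\{1,c|\zeta|\}\le g\le\max\{1,C|\zeta|\},\qquad g-\calib\ge c\,d .
\]
The first two inequalities imply \eqref{G2}, and hence $g\in\mathcal G$.

We now argue as in Lemma \ref{calibrated}, using the $\Gamma$-convergence theorem of \cite{CDMSZ}. Let $\Delta_j$ be the value of $\ghom-\calib$ at $(f_j,(-A_j,1))$. Splitting off a rail and using $A_j=\frac12(B_{j+1}+A_{j+1})$, we find $0\le\Delta_j\le\frac12\Delta_{j+1}$. Hence $\ghom(f_0,e_3)=\calib(f_0,e_3)$. It remains to prove that every competitor $u$ for $Y_t(f_0,e_3)$ satisfies
\[
\eta:=\frac1{t^2}\int_{S_u}d\,\,d\hs^2\ge\exp\big(-C\sqrt{\log t}\,\big).
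\]
We may assume that $\eta\le1$.

\smallskip\noindent\textbf{Step 2.} We integrate along vertical lines. All norms below are averaged $L^1$ norms, or total variations, on the base of $Q_t$. Orient $S_u$ by $\nu_3\ge0$. A jump with $d$ below a small constant is close to a unique type of rail or stroke. All other jumps satisfy $|u^+-u^-|\le Cd$.

On the vertical line over $x'$, let $n_j$ and $N_j$ count the jumps close to rails and to strokes of index $j$, and let $\varpi(x')$ be the sum of $d$ over all jumps. Then $\|\varpi\|\le\eta$ and
\begin{equation}\label{stack}
\Big|\sum_jN_jf_j+\sum_jn_j(f_j-f_{j+1})-f_0\Big|\le C\varpi .
\end{equation}
The vector in \eqref{stack} has integer components, so it vanishes where $\varpi<c$. There we have exactly one stroke, of some index $k(x')\in\{0,1,2,3\}$, and $n_j=n_3+\chi_{\{j<k\}}$. Where $\varpi\ge c$ we set $k:=0$. By \eqref{stack}, at such points $\sum N_j$ and the differences $n_i-n_j$ are at most $C\varpi$ in absolute value.

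Let $\Psi(x'):=\int(u_{f_0,0,e_3}-u)\,dx_3$, which vanishes near the boundary of the base. Its derivative is the projection of $-D_{x'}u$. Therefore
\[
\Big\|D\Psi-\sum_jN_jf_j\otimes B_j-\sum_jn_j(f_j-f_{j+1})\otimes A_j\Big\|\le C\eta .
\]
Set $\Psi':=\Psi_0+\Psi_2$ and $\Psi'':=\Psi_1+\Psi_3$. Since $A_0-A_1+A_2-A_3=0$, the common part of the $n_j$ does not contribute to their derivatives. Computing the four cases gives
\begin{equation}\label{tartar}
\|D\Psi'-(0,\alpha'_k)\|+\|D\Psi''-(\alpha''_k,0)\|\le C\eta,\qquad\alpha'=(2,0,-1,1),\quad\alpha''=(0,-1,1,2).
\end{equation}
Up to an exchange of rows, this is a Tartar square: each of $\alpha'_k$ and $\alpha''_k$ determines $k$.

\smallskip\noindent\textbf{Step 3.} We run the bootstrap. Extend $\Psi$ and $k$ periodically, and let
\[
o(r):=\sup_{|z|\le r}\big\|\chi_{\{k(\cdot+z)\ne k\}}\big\|.
\]
The mollification of $\alpha'_k$ at scale $r$ is within $Co(r)$ of $\alpha_k'$. By \eqref{tartar} and $\partial_1\partial_2\Psi'=\partial_2\partial_1\Psi'$, its derivative in $x_1$ has norm at most $C\eta/r$. The same holds for $\alpha''_k$ and $x_2$. Translating first in $x_1$ and then in $x_2$, we obtain
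\begin{equation}\label{boot3}
o(\lambda r)\le Co(r)+C\lambda\eta\qquad\text{for all }\lambda\ge1.
\end{equation}
By \eqref{tartar}, the mean of $(\alpha'_k,\alpha''_k)$ is at most $C\eta$, whereas this vector never vanishes. Hence $o(2t)\ge c-C\eta$.

To estimate $o$ at small scales, let $\psi$ be Lipschitz, with $\psi=0$ on $(-\infty,\frac13]$ and $\psi=1$ on $[\frac23,+\infty)$, and set
\[
h(x'):=\int\Big(\chi_{\{x_3>0\}}-\psi\Big(\sum_ju_j\Big)\Big)\,dx_3 .
\]
The components of a rail add up to zero, and $\sum N_j\le1+C\varpi$, so $\|Dh\|\le C$. Where $\varpi<c$, $h$ is the height of the stroke. Thus $\dist(h-B_k\cdot x',\Z)\le C\varpi$ almost everywhere.

Let $|z|\le r\le1$, and let $x'$ and $x'+z$ lie in the base, with $k(x')=i\ne j=k(x'+z)$. Then
\[
\dist((B_i-B_j)\cdot x',\Z)\le C\big(r+|h(x'+z)-h(x')|+\varpi(x')+\varpi(x'+z)\big).
\]
The right-hand side has norm at most $C(r+\eta)$. For any $\gamma>0$, the left-hand side is below $\gamma$ on a fraction at most $C\gamma$ of the base. Chebyshev's inequality gives $o(r)\le C\sqrt{r+\eta}$.

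Finally, we iterate \eqref{boot3} from $r=1/t$, with $\lambda:=\exp\sqrt{\log t}$. After $l\le2\sqrt{\log t}+2$ steps we reach the scale $2t$, and find $c\le C^{l}\big(\sqrt{1/t+\eta}+\lambda\eta\big)$. For large $t$ this implies $\eta\ge\exp(-C\sqrt{\log t})$.
\end{proof}

\section*{Appendix. Concentration of the minimal energy}
\setcounter{thm}{0}
\renewcommand{\thethm}{A.\arabic{thm}}

We prove the fluctuation estimate used above. It holds for squares as well as for flat boxes, and requires no functional inequality.

\begin{prop}\label{concentration}
Let $n=2$, let $g$ satisfy {\rm(H1)}, {\rm(H2)}, and {\rm(H4)}, and let $\phi$ be a step datum on a rectangle $R$ with sides at most $\ell$, where $\ell\ge1$. Then
\[
P\big(|\mm(\phi,R)-\E\,\mm(\phi,R)|>C\beta^2\ell^{3/4}\big)\le C\exp(-c\ell^{1/4}).
\]
\end{prop}

\begin{proof}
Let $B:=\lceil\ell^{1/4}\rceil+2$. For $o\in\{0,\dots,B-1\}$, let $K_o$ be the closed set where at least one coordinate belongs to $o+[0,1]+B\Z$. Let $X_o$ be the value of $\mm(\phi,R)$ when $g$ is replaced by $\beta$ on $K_o$. All these infima are at most $4\beta\ell$, so we need only consider competitors with $\hs^1(S_u)\le5\beta\ell$. Each point belongs to at most four of the sets $K_o$, whence
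\[
\mm(\phi,R)\le\min_oX_o\le\mm(\phi,R)+C\beta^2\ell/B .
\]

Fix $o$. The complement of $K_o$ consists of open squares $S_i$ at mutual distance at least $1$. By (H4) and Remark \ref{basic}(iii), $X_o$ is a measurable function of independent variables $g_i$, where $g_i$ is the sequence of the energies in $S_i\cap R$ of a countable family of competitors.

Let $u$ be an almost minimiser for $(g_i)$, and let $(g_i')$ be another value. In each square with $g_i'\ne g_i$ we either keep $u$ or replace it by a constant. Up to an arbitrarily small error, this gives
\[
X_o(g')\le X_o(g)+\sum_{i:\,g_i'\ne g_i}\alpha_i,\qquad\alpha_i:=\beta\min\{\hs^1(S_u\cap S_i),4B\}.
\]
The weights $\alpha_i$ do not depend on $g'$, and $\sum_i\alpha_i^2\le20\beta^3B\ell$.

Talagrand's inequality \cite[Theorem 4.1.1]{Ta} states that $P(A)P(d_A\ge r)\le e^{-r^2/4}$ on a product space, where
\[
d_A(g):=\sup_{|\alpha|\le1}\,\inf_{g'\in A}\sum_{i:\,g'_i\ne g_i}\alpha_i .
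\]
Taking $A=\{X_o\ge a+r\}$, we obtain
\[
P(X_o\le a)\,P(X_o\ge a+r)\le\exp\big(-r^2/(80\beta^3B\ell)\big)\qquad\text{for all }a\in\R,\ r>0.
\]
We choose $r=\beta^2\ell^{3/4}$ and take a union bound over $o$. Outside an event of probability at most $C\exp(-c\ell^{1/4})$, the value $\mm(\phi,R)$ is then within $C\beta^2\ell^{3/4}$ of the smallest of the medians of the $X_o$. Since $0\le\mm(\phi,R)\le4\beta\ell$, this number is within $C\beta^2\ell^{3/4}$ of $\E\,\mm(\phi,R)$.
\end{proof}

\end{document}
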